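\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\bs}{\mathbin{\natural}}

\title[The Torelli group of a non-orientable surface]
{Finite generation of the Torelli group of a non-orientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1983, Johnson proved that the Torelli group of an orientable surface of
genus at least $3$ is finitely generated. For a closed non-orientable surface
$N_g$, Hirose and Kobayashi found two normal generators of the Torelli group,
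which left open whether the group itself is finitely generated. We prove that
it is, for every $g\geq 27$ and for every odd $g\geq 19$. For odd $g$, the
proof combines a linearity relation among the maps which push handles, the
bounded generation of the symplectic group, and a computation in the braid
group of two points. The case of even $g$ is then deduced from a generation
theorem by subgroups which fix one-sided curves.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}\label{sec:intro}

For a compact connected surface $Y$, let $\M(Y)$ be the group of isotopy
classes of homeomorphisms which fix $\partial Y$ pointwise, and let $\I(Y)$
be the kernel of its action on $H_1(Y;\Z)$. We write $\Sigma_{h,b}$ and
$N_{g,b}$ for the orientable and the non-orientable surface of genus $h$ and
$g$ with $b$ boundary components, and we omit $b$ if it is $0$. The object of
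this paper is $\I(N_g)$, the Torelli group of $N_g$.

In the orientable case, the question of finite generation was settled long
ago. Johnson \cite{johnson} proved that $\I(\Sigma_h)$ and $\I(\Sigma_{h,1})$
are finitely generated for $h\geq 3$, while McCullough and Miller \cite{mm}
proved that $\I(\Sigma_2)$ is not. Putman \cite{putman} later found much
smaller generating sets, and Ershov--He \cite{eh} and Church--Ershov--Putman
\cite{cep} extended finite generation to deeper subgroups in large genus.

In the non-orientable case, the closest known result is the following. Here
and below, $t_c$ denotes a Dehn twist about a two-sided curve $c$. Twists
about curves in a common orientable subsurface are taken in the same
direction.

\begin{thm}[Hirose--Kobayashi \cite{hk}]\label{th:hk}
For $g\geq 5$, the group $\I(N_g)$ is the normal closure in $\M(N_g)$ of two
elements $t_c$ and $t_{c'}t_{c''}^{-1}$, where $c$ bounds a subsurface
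$N_{2,1}$, the curves $c',c''$ cobound a subsurface $\Sigma_{1,2}$, and both
subsurfaces have non-orientable complement.
\end{thm}

Kobayashi \cite{kobayashi} obtained normal generators for surfaces with
boundary as well. The generating sets which these results provide are
infinite, and as far as we know, it has not been decided for any $g\geq 5$
whether $\I(N_g)$ is finitely generated. Our main theorem answers this in all
but finitely many genera.

\begin{thm}\label{th:main}
The group $\I(N_g)$ is finitely generated for all $g\geq 27$ and for all odd
$g\geq 19$.
\end{thm}

We deduce it from two results on surfaces of odd genus with one boundary
component. By a \emph{handle} in $Y$ we mean a subsurface
$T\cong\Sigma_{1,1}$. Let $P_Y(T)\subset\I(Y)$ be the group of mapping
classes which push $T$ along orientation preserving loops (see
Section~\ref{sec:push}). For a subsurface $S\subset Y$, let $P_Y(S)$ be the
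group generated by the $P_Y(T)$ with $T\subset S$. A \emph{Klein twist} is a
Dehn twist about the boundary of a subsurface $N_{2,1}$. We denote by $E(Y)$
the normal subgroup of $\M(Y)$ generated by all the $P_Y(T)$ and all the
Klein twists.

\begin{thm}\label{th:odd}
Let $R=N_{2h+1,1}$ with $h\geq 9$, and let $S\cong\Sigma_{h,2}$ be the
complement of a M\"obius band in $R$. Then $E(R)$ is generated by $P_R(S)$
and finitely many Klein twists, and it is finitely generated.
\end{thm}

A \emph{pencil} in $Y$ consists of four one-sided simple closed curves which
cross one another transversally at a common point, are otherwise disjoint,
and have connected non-orientable complement.

\begin{thm}\label{th:pencil}
Let $R=N_{2h+1,1}$ with $h\geq 12$, and let $\nu_1,\ldots,\nu_4$ be a pencil
in $R$. Then $E(R)$ is generated by the four groups $E(R\setminus\nu_i)$.
\end{thm}

\begin{remark}
Some ingredients of the proof have precedents. Our starting point is
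Johnson's generating set \cite{johnson}. The combination of Tavgen's bounded
generation theorem \cite{tavgen} with a finiteness property of single
transvections was used by Gaifullin \cite{gaifullin} for the homology of
orientable Torelli groups. We apply it to subgroups instead of modules. In
Sections~\ref{sec:cut} and~\ref{sec:odd}, we replace conjugation by the
motion of one point with conjugation by the motion of another. This is a
variant of the standard argument that fiber products of groups are finitely
generated. Commutation of mapping classes with disjoint supports is also the
basic tool of \cite{eh} and \cite{cep}.
\end{remark}

The paper is arranged as follows. Section~\ref{sec:push} collects facts about
pushing handles and draws a consequence from Johnson's theorem.
Section~\ref{sec:method} presents our method, which turns questions about the
groups $P_Y(T)$ into questions about a lattice. In Section~\ref{sec:cut}, we
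introduce a group attached to a non-separating curve and treat the surface
$\Sigma_{h,2}$. Theorem~\ref{th:odd} is proved in Section~\ref{sec:odd}, and
Theorems~\ref{th:pencil} and~\ref{th:main} in Section~\ref{sec:main}.

The symbol $Y\setminus F$ stands for the compact surface obtained by removing
an open regular neighborhood of $F$, and $\bs$ for the boundary connected
sum. A group of mapping classes of a subsurface and its image in the mapping
class group of a larger surface are denoted by the same symbol. We use the
Birman exact sequence, the lantern relation and the change of coordinates
principle freely; see \cite{fm}, and \cite{korkmaz} for non-orientable
surfaces.

\section{Pushing handles and Johnson's generators}\label{sec:push}

Let $Y$ be a surface with non-empty boundary. We write $\widetilde Y$ for its
orientation double cover if $Y$ is non-orientable, and for $Y$ itself
otherwise. Put $\pi^+(Y)=\pi_1(\widetilde Y)$. This group is generated by
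simple loops, even if the base point lies on $\partial Y$. Indeed, in the
non-orientable case $\pi_1(Y)$ has a basis of one-sided simple loops $x_i$
meeting only at the base point. Then $\pi^+(Y)$ is generated by the $x_i^2$
and one product of $x_i^{\pm1}$ and $x_j^{\pm1}$ for each pair $i<j$, and we
can choose a product which is simple.

Let $T\subset Y$ be a handle and let $Y/T$ be the surface in which $T$ is
replaced by a disk. The kernel of $\M(Y\setminus T)\to\M(Y/T)$ is the image
of the fundamental group of the unit tangent bundle of $\widetilde{Y/T}$. We
define $P_Y(T)$ to be the image of this kernel in $\M(Y)$. It is finitely
generated, and $fP_Y(T)f^{-1}=P_Y(f(T))$ for $f\in\M(Y)$. It is also
generated by $t_{\partial T}$ and the elements $t_ct_{c'}^{-1}$ such that
$c,c',\partial T$ bound a pair of pants outside $T$, so that
$P_Y(T)\subset\I(Y)$.

Suppose that $c,c'$ cobound a subsurface $\Sigma_{k,2}$, or that $c$ bounds a
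subsurface $\Sigma_{k,1}$, and that this subsurface contains disjoint handles
$T_1,\ldots,T_k$. By cutting off the handles one at a time, we see that
\begin{equation}\label{eq:bp}
t_ct_{c'}^{-1},\ \text{respectively}\ t_c,\ \text{belongs to}\
\langle P_Y(T_1),\ldots,P_Y(T_k)\rangle .
\end{equation}

\begin{lem}\label{lem:vk}
Let each of $F_1,F_2$ be a subsurface or a simple closed curve disjoint from
$T$, with $F_1\cap F_2$ finite. Assume that the complement of $F_1\cup F_2$
is connected, and that it is non-orientable if $Y$ is. Then $P_Y(T)$ is
generated by $P_{Y\setminus F_1}(T)$ and $P_{Y\setminus F_2}(T)$.
\end{lem}
\begin{proof}
The preimages of the complements of $F_1$ and $F_2$ in $\widetilde{Y/T}$ have
connected intersection, and they cover all but finitely many points. By van
Kampen's theorem their fundamental groups generate $\pi^+(Y/T)$.
\end{proof}

Next we recall Johnson's generators. A regular neighborhood of a chain
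$(c_1,\ldots,c_n)$ of curves in an orientable surface is a double cover of a
disk branched at $n+1$ points. It retracts onto the preimage of a star
joining an unbranched point to the branch points. This is a graph with two
vertices and $n+1$ edges, in which $c_i$ is the union of the $i$-th and the
$(i+1)$-st edges. Any $2k+1$ edges have a neighborhood $\Sigma_{k,1}$. Any
$2k$ edges have a neighborhood $\Sigma_{k-1,2}$, whose boundary curves
$\gamma,\gamma'$ are exchanged by the covering involution. The element
$t_\gamma t_{\gamma'}^{-1}$ is called an \emph{odd subchain map}.

\begin{thm}[Johnson \cite{johnson}]\label{th:johnson}
Let $h\geq3$ and regard $\Sigma_{h,1}$ as a neighborhood of a chain
$(c_1,\ldots,c_{2h})$. There is a curve $\beta$ in a neighborhood of
$c_1\cup\cdots\cup c_4$ such that $\I(\Sigma_{h,1})$ is generated by the odd
subchain maps of the two chains $(c_1,\ldots,c_{2h})$ and
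$(\beta,c_5,\ldots,c_{2h})$.
\end{thm}

\begin{prop}\label{prop:split}
Let $S=T\bs S'\cong\Sigma_{h,1}$, where $T$ is a handle and $h\geq4$. Then
$\I(S)$ is generated by $P_S(T)$ and $P_S(S')$.
\end{prop}
\begin{proof}
We may assume that $T$ is a neighborhood of $c_{2h-1}\cup c_{2h}$, that $S'$
contains $c_1,\ldots,c_{2h-3}$ and $\beta$, and that $c_{2h-2}$ crosses the
arc $T\cap S'$ twice. For either chain, the last three edges span $T$ and the
other edges span a subsurface of $S'$. Consider the map
$t_\gamma t_{\gamma'}^{-1}$ given by $2k$ edges, $k\geq2$, of which $s$ are
among the last three. If $s\neq2$, then the subsurface bounded by
$\gamma,\gamma'$ contains $k-1$ disjoint handles each of which is $T$ or lies
in $S'$, and \eqref{eq:bp} applies.

Let $s=2$. These two edges form a curve $z\subset T$, and the others span a
subsurface $Q\cong\Sigma_{k-2,2}$ of $S'$ with boundary curves $z',z''$. The
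curves $\gamma$ and $\gamma'$ are band sums of the two sides of $z$ with $z'$
and $z''$, along two arcs each of which crosses $T\cap S'$ once. Join these
arcs inside $T\cap S'$, and let $V\cong\Sigma_{k-1,1}$ be the subsurface of
$S'$ obtained by adding the resulting band to $Q$. If we cut $T\bs V$ along
$z$ and remove $Q$, we obtain a disk with four holes placed at the corners of
a rectangle. The two left holes come from $z$, the upper right one is $z'$
and the lower right one is $z''$. The curves $\partial T$, $\partial V$,
$\gamma$, $\gamma'$ surround the left, right, upper and lower sides.

Let $\epsilon$ surround the diagonal from the lower left to the upper right
corner, and let $\delta$ and $\delta'$ surround the triangles above and below
this diagonal. For one of the two orientations of $S$, the lantern relations
of the triangles read
$$
t_\epsilon t_\gamma t_{\partial T}=t_z^2t_{z'}t_\delta,\qquad
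t_\epsilon t_{\gamma'}t_{\partial V}=t_zt_{z'}t_{z''}t_{\delta'} .
$$
Eliminating $t_\epsilon$, we obtain
$$
t_{\gamma'}^{-1}t_\gamma=t_{\partial V}\,(t_zt_{\delta'}^{-1})\,
(t_{z'}t_{z''}^{-1})\,(t_{z'}^{-1}t_\delta)\,t_{\partial T}^{-1}.
$$
The first three factors lie in $P_S(V)$ by \eqref{eq:bp}, and the last two
lie in $P_S(T)$.
\end{proof}

From now on, $S$ denotes a surface $\Sigma_{h,b}$ with $h\geq 5$ and
$b\in\{1,2\}$. We put
$$
L(S)=P_S(S),\qquad \Lambda=H_1(S;\Z).
$$
The group $L(S)$ is normal in $\M(S)$. If $b=1$, it equals $\I(S)$ and is
finitely generated. We write $x\cdot y$ for the intersection form on
$\Lambda$. Its radical is $0$ if $b=1$, and is generated by the class $d$ of
a boundary component if $b=2$. Let $\Sp(\Lambda)$ be the group of isometries
which fix the radical pointwise. It is $\Sp(2h,\Z)$, extended for $b=2$ by
the maps $x\mapsto x+(y\cdot x)d$. These maps are induced by pushing a
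boundary component, so $\M(S)\to\Sp(\Lambda)$ is surjective.

A \emph{plane} is a sublattice $(z,z')=\Z z+\Z z'$ with $z\cdot z'=1$. A
handle $T$ determines the plane $H_1(T)$. A \emph{frame} is a sequence
$y_1,\ldots,y_m$ of mutually orthogonal vectors such that the map
$\Lambda\to\Z^m$ given by intersection with them is onto. Equivalently, the
$y_i$ are primitive vectors of $m$ mutually orthogonal planes. For $m=1$ we
speak of a \emph{unimodular} vector. The group $\Sp(\Lambda)$ acts
transitively on sequences of $m$ mutually orthogonal planes with symplectic
bases. Hence such planes are represented by disjoint handles, and frames by
disjoint curves with connected complement.

\begin{lem}\label{lem:trans}
The kernel of $\M(S)\to\Sp(\Lambda)$ is generated by $L(S)$ and boundary
twists. Two handles with the same plane lie in the same $L(S)$-orbit, and so
do two non-separating curves with the same homology class.
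\end{lem}
\begin{proof}
The first assertion is clear for $b=1$. For $b=2$, the Birman sequence shows
that the kernel is generated by $\I(\Sigma_{h,1})$, a boundary twist, and the
pushes of that boundary component along the commutator subgroup of
$\pi_1(\Sigma_{h,1})$. This fundamental group is generated by simple loops
any two of which cross once. Hence its commutator subgroup is normally
generated by boundaries of handles. The push around $\partial T$ lies in
$P_S(T)$ up to a boundary twist, and the first assertion follows.

Let $H_1(T)=H_1(T')$, write $S=T\bs S'$, and choose $f\in\M(S)$ with
$f(T)=T'$. Composing $f$ with an element of $\M(T)\times\M(S')$, we may
assume that it acts trivially on $\Lambda$. This proves the assertion on
handles. Homologous non-separating curves lie in handles with the same plane,
and a non-separating curve in a handle is determined by its homology class.
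\end{proof}

\section{Method of the proofs}\label{sec:method}

In this section, $S$ is a subsurface of $Y$, and $J$ is a subgroup of $\M(Y)$
containing $L(S)$. We call a plane $U\subset\Lambda$ \emph{good} for $J$ if
$P_Y(T)\subset J$ for a handle $T\subset S$ with $H_1(T)=U$. By
Lemma~\ref{lem:trans}, this does not depend on the choice of $T$. The next
proposition says that pushing a handle $(z,z')$ is, in a weak sense, an
affine function of $z'$.

\begin{prop}\label{prop:par}
Let $U=(z,z')$ be a plane and let $y_1,\ldots,y_4$ be a frame in $U^\perp$.
If the six planes
$$
(z,z'+y),\qquad y\in\{y_1,\ y_2,\ y_1+y_2,\ y_3,\ y_4,\ y_3+y_4\},
$$
are good, then so is $U$.
\end{prop}
\begin{proof}
Choose a handle $T$ representing $U$ and disjoint subsurfaces
$V,V'\cong\Sigma_{2,1}$ of $S\setminus T$ such that $y_1,y_2$ is a frame in
$H_1(V)$ and $y_3,y_4$ is a frame in $H_1(V')$. By Lemma~\ref{lem:vk} and
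symmetry, it suffices to prove $P_{Y\setminus V}(T)\subset J$.

We draw $\Sigma=T\bs V\subset S$ as a disk with three handles $W_1,T,W_2$ in
a row, where $V$ is obtained by joining $W_1$ and $W_2$ below $T$. Let
$\Sigma_i=T\bs W_i$ be the subsurface around $T$ and its neighbor $W_i$. Take
two parallel non-separating curves in $T$, and form the band sum of the left
one with a non-separating curve in $W_1$, and of the right one with such a
curve in $W_2$. This gives disjoint curves in $\Sigma_1$ and $\Sigma_2$.
Changing the picture by an element of $\M(T)\times\M(V)$, we may assume that
their classes are $z+y_1$ and $z+y_2$. Let $\sigma_1,\sigma_2$ be the twists
about them, in the directions for which $\sigma_i(z')=z'+z+y_i$. They
commute, and the handles $\sigma_1(T)$, $\sigma_2(T)$, $\sigma_1\sigma_2(T)$
represent good planes.

Let $\gamma$ be a two-sided simple closed curve in $Y\setminus\Sigma$, joined
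by an arc to the top point of $\partial\Sigma$. For $X=T,W_2,\Sigma_2$, let
$\gamma_X$ be the band sum of $\gamma$ and $\partial X$ along this arc,
continued straight to $X$, and put
$$
\varphi_X=t_{\gamma_X}t_\gamma^{-1}t_{\partial X}^{-1}.
$$
The surface $(Y\setminus V)/T$ retracts onto $Y\setminus\Sigma$, and
$\pi^+(Y\setminus\Sigma)$ is generated by simple loops. Hence
$P_{Y\setminus V}(T)$ is generated by $t_{\partial T}\in L(S)$ and elements
of the form $\varphi=\varphi_T$.

By the lantern relation, $\varphi_{\Sigma_2}$ equals $\varphi\varphi_{W_2}$
or $\varphi_{W_2}\varphi$. In the second case we replace the three elements
by their inverses. Since $\sigma_2$ commutes with $\varphi_{\Sigma_2}$, we
obtain
$$
\varphi^{-1}\sigma_2\varphi\sigma_2^{-1}
=\varphi_{W_2}\sigma_2\varphi_{W_2}^{-1}\sigma_2^{-1}.
$$
The right hand side commutes with $\sigma_1$, because $\varphi_{W_2}$ is
supported outside $\Sigma_1$. Writing ${}^f\!\varphi=f\varphi f^{-1}$, we
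conclude that
$$
\varphi={}^{\sigma_2}\!\varphi\cdot({}^{\sigma_1\sigma_2}\!\varphi)^{-1}\cdot
{}^{\sigma_1}\!\varphi .
$$
All three factors lie in $J$.
\end{proof}

We give two applications. The first uses the theorem of Tavgen \cite{tavgen}
that, for $h\geq2$, every element of $\Sp(2h,\Z)$ is a product of a bounded
number of elements of the root subgroups. An element of a short root subgroup
is a product of powers of three fixed transvections. It follows that
\begin{equation}\label{eq:tavgen}
\Sp(\Lambda)=\langle s_1\rangle\langle s_2\rangle\cdots\langle s_m\rangle
\end{equation}
for finitely many elements $s_i$ such that $s_i-1$ has rank one.

\begin{prop}\label{prop:fg}
If $L(S)$ is finitely generated, then so is $P_Y(S)$.
\end{prop}
\begin{proof}
For a set $\mathcal F$ of planes, let $\overline{\mathcal F}$ be the set of
planes which are good for the group generated by $L(S)$ and the $P_Y(T)$ with
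$T\subset S$ and $H_1(T)\in\mathcal F$. Call a set of planes \emph{small} if
it is contained in $\overline{\mathcal F}$ for a finite set $\mathcal F$. We
have to show that the set of all planes is small.

First we show that the planes containing a given unimodular vector $z$ form a
small set. They are the points of an affine lattice with translation group
$\Lambda'=z^\perp/\Z z$, and $U^\perp\cong\Lambda'$ for each such plane $U$.
Choose an origin and a Euclidean inner product $[\ ,\ ]$. For every real unit
vector $v$, there is a frame $y_1,\ldots,y_4$ in $\Lambda'$ with $[v,y_i]<0$
for all $i$. Indeed, unimodular vectors span $\Lambda'$, so we can choose a
frame with $[v,y_1]<0$ and add a large multiple of $y_1$ to the other three
vectors. By compactness of the unit sphere, finitely many frames suffice to
achieve $[v,y_i]\leq-\varepsilon$ for all $v$, with a fixed $\varepsilon>0$.
Hence for every lattice point of sufficiently large norm, there is a frame
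such that the six points of Proposition~\ref{prop:par} have smaller norm. The
claim follows by induction on the norm.

Now let $s$ be one of the $s_i$. Every plane $U$ contains a primitive vector
fixed by $s$, so $\langle s\rangle U$ is small by the above. The operation
$\mathcal F\mapsto\overline{\mathcal F}$ commutes with $\Sp(\Lambda)$,
because $L(S)$ is normal in $\M(S)$. Therefore $\langle s\rangle\mathcal G$
is small whenever $\mathcal G$ is. By \eqref{eq:tavgen}, the orbit of a plane
is small, and this orbit consists of all planes.
\end{proof}

For the second application, let $\Lambda=\Lambda_0\oplus\Lambda_1$ be an
orthogonal decomposition such that $\Lambda_1$ is unimodular and $\Lambda_0$
contains $8$ mutually orthogonal planes. We say that a plane with symplectic
basis
$$
(x+u,\ x'+u'),\qquad x,x'\in\Lambda_1,\quad u,u'\in\Lambda_0,
$$
has \emph{type} $(x,x')$. It is \emph{generic} if intersection with $u$ and
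$u'$ maps $\Lambda_0$ onto $\Z^2$.

\begin{prop}\label{prop:descent}
Let $X$ be a generating set of $\Lambda_1$. If all generic planes of type
$(x,x')$ with $x,x'\in X\cup\{0\}$ are good, then all planes are good, that
is, $P_Y(S)\subset J$. The same holds if $x$ and $x'$ range over two
different generating sets, with $0$ added to each.
\end{prop}
\begin{proof}
Any $m$ vectors of $\Lambda_0$ lie in the sum of the radical and $m$ mutually
orthogonal planes. So for $m\leq4$ there are four mutually orthogonal planes
$(e_i,f_i)$ in $\Lambda_0$ which are orthogonal to the given vectors. Call a
type good if all planes of that type are good.

We claim that a type is good as soon as its generic planes are. Let
$(z,z')=(x+u,x'+u')$. Choose the $(e_i,f_i)$ orthogonal to $u,u'$ and apply
Proposition~\ref{prop:par} with $y_i=e_i$. This reduces us to planes of the
same type for which there is $v'\in\Lambda_0$ with $u\cdot v'=0$ and
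$u'\cdot v'=1$. Now choose the $(e_i,f_i)$ orthogonal to $u,u',v'$, and apply
Proposition~\ref{prop:par} with the roles of $z$ and $z'$ exchanged. The six
resulting planes are generic and of the same type. This proves the claim.

Next let $U=(z,z')$ be generic and let $x_1,\ldots,x_4\in\Lambda_1$ be
arbitrary. We construct a frame in $U^\perp$ with these
$\Lambda_1$-components. Let $v,v'\in\Lambda_0$ be dual to $u,u'$, and add to
$x_i$ a combination of $v,v'$ to obtain $y_i^0\in U^\perp$. Choose the
$(e_i,f_i)$ orthogonal to $u,u',v,v'$, and put
$$
y_i=y_i^0+e_i+\sum_{j>i}(y_i^0\cdot y_j^0)f_j .
$$
Then $y_i\cdot y_j=0$ and $y_i\cdot f_j=\delta_{ij}$, as required.

Suppose that the types $(x,0)$, $(x,x')$, $(x,x'')$ are good. Using frames
with components $(-x',-x'',-x',-x'')$ and $(x',x',x',x')$ in
Proposition~\ref{prop:par}, we see that the types $(x,x'+x'')$ and $(x,-x')$
are good. Thus, if $(x,0)$ is good, the vectors $x'$ with $(x,x')$ good form
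a subgroup. The same holds in the first variable, and the proposition
follows.
\end{proof}

\section{The group attached to a non-separating curve}\label{sec:cut}

In this section, $Y$ is either $S$ or the surface $R$ of
Theorem~\ref{th:odd}, and $z$ is a non-separating curve in $S$. Let $Y^z$ be
obtained from $Y\setminus z$ by capping the two new boundary components with
disks. Let $\B(z)\subset\M(Y)$ be the image of the kernel of
$\M(Y\setminus z)\to\M(Y^z)$, and put
$$
K(z)=\B(z)\cap\I(Y).
$$
We have $fK(z)f^{-1}=K(f(z))$. The group $K(z)$ contains $P_Y(T)$ for every
handle $T\supset z$, and it contains the Klein twist of every subsurface
$N_{2,1}\supset z$. Mapping classes supported outside $z$ normalize $\B(z)$.
Hence
\begin{equation}\label{eq:comm}
\rho\varphi\rho^{-1}\in K(z)\,\varphi\qquad
\text{for }\rho\in\B(z)\text{ and }\varphi\in\I(Y)
\text{ supported outside }z .
\end{equation}
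We shall use \eqref{eq:comm} for the following elements. If $T\subset S$ is a
handle disjoint from $z$ and $x$ is a non-separating curve in $T$, then
pushing one of the two disks once around $x$ inside $S$ gives
\begin{equation}\label{eq:eichler}
\rho\in\B(z)\cap\M(S)\quad\text{with}\quad
\rho(v)=v\pm(v\cdot x)z\quad(v\in H_1(T)),
\end{equation}
where either sign can be chosen.

Lift $S^z$ to $\widetilde{Y^z}$, and let $p_0,q_0$ be the centers of the two
lifted disks. Let $B$ be the fundamental group, based at $(p_0,q_0)$, of the
space of pairs $(p,q)$ of points of $\widetilde{Y^z}$ with distinct images in
$Y^z$. Pushing the disks gives a surjection from $B$ onto the quotient of
$\B(z)$ by its central subgroup $\langle t_z\rangle$. For a subgroup
$J\subset\I(Y)$, let $J^\flat\subset B$ be the preimage of the image of
$J\cap\B(z)$. We define
$$
\theta\colon B\longrightarrow H_1(\widetilde{Y^z};\Z)
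$$
to be the class of the loop traced by $q$ minus that of the loop traced
by~$p$.

\begin{lem}\label{lem:theta}
$\mathrm{(i)}$ If $\Ker\theta\subset J^\flat$, then $K(z)\subset J$.

$\mathrm{(ii)}$ If $Y=S$, then $\Ker\theta\subset L(S)^\flat$.
\end{lem}
\begin{proof}
(i) The group $\I(Y)$ acts trivially on $H_1(\widetilde Y;\Q)$. To see this
for $Y=R$, decompose this space into the eigenspaces $H^\pm$ of the covering
involution. Both are isotropic, we have $H^+\cong H_1(R;\Q)$, and the radical
lies in $H^+$. Hence $H^-$ embeds equivariantly in the dual of $H^+$.

Let $\varphi\in K(z)$ come from $\xi\in B$, and let $x\subset S$ be a curve
meeting $z$ once. Modulo the classes of the lifts of $z$, the map $\varphi$
changes the class of the lift of $x$ by $\pm\theta(\xi)$. Therefore
$\theta(\xi)=0$, and so $\varphi t_z^n\in J$ for some $n$. As $t_z^n\in\I(Y)$,
we have $n=0$.

(ii) Put $\pi=\pi_1(S^z)$. The kernel of the surjection $B\to\pi\times\pi$ is
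normally generated by a meridian of the diagonal. The normal subgroup
$L(S)^\flat$ contains this meridian and the loops in which $p$ and $q$ move
together, because these give $P_S(T)$ for a handle $T\supset z$. The normal
closure of the diagonal subgroup of $\pi\times\pi$ is the kernel of the
difference map to $H_1(S^z)$, and the assertion follows.
\end{proof}

We shall place $p_0$ and $q_0$ next to each other on the boundary of a
subsurface $F\subset\widetilde{Y^z}$ whose interior projects injectively to
$Y^z$. Then $F_p\subset B$ denotes the subgroup in which $p$ moves in $F$
while $q$ stays at $q_0$, and similarly for $F_q$. We write $B(F)$ for the
subgroup in which both points move in $F$. It is generated by $F_p$, $F_q$
and the meridian $\omega$ of the diagonal along the short arc from $p_0$ to
$q_0$. If $F$ has positive genus, then
\begin{equation}\label{eq:BF}
B(F)=\langle F_p,F_q\rangle,
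\end{equation}
because the commutator of a simple loop of $p$ and a simple loop of $q$ which
cross once is conjugate to $\omega^{\pm1}$ by an element of $F_q$.

\begin{prop}\label{prop:two}
Let $S=A\bs S_0$, where $A$ is an annulus, $S_0\cong\Sigma_{h,1}$ and
$h\geq9$. Then $L(S)=P_S(S_0)$, and this group is finitely generated.
\end{prop}
\begin{proof}
Put $Y=S$ and $L'=P_S(S_0)$. This group is finitely generated by
Proposition~\ref{prop:fg}, and it is normalized by $\M(S_0)$.

First we prove that $K(z)\subset L'$ for every non-separating curve
$z\subset S_0$. Put $F=S_0^z$ and move $p_0,q_0$ to the arc $A\cap F$. Let
$d_p,d_q\in B$ be the loops in which one point goes around $A$. Then $d_q$
commutes with $F_p$, and $d_p$ commutes with $F_q$. After exchanging the
names of $p$ and $q$ if necessary, $\delta=d_qd_p$ is the loop in which the
two points go around $A$ together. It pushes a handle of $S_0$, so
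$\delta\in L'^{\flat}$. With the proper direction of $\omega$, the full twist
$\delta\omega$ is central in $B(A)$.

Let $\Gamma=\langle B(F),\delta\rangle$. Conjugation by
$d_q=\delta d_p^{-1}$ maps $F_p$, $F_q$ and $\delta\omega$ into $\Gamma$, so
$d_q\Gamma d_q^{-1}\subset\Gamma$ by \eqref{eq:BF}. The half twist exchanging
$p_0$ and $q_0$ normalizes $B(F)$ and commutes with $\delta$, and it or its
inverse conjugates $d_q$ to $d_p$. Hence $d_p\Gamma d_p^{-1}\subset\Gamma$ as
well. Since $d_q^{-1}=d_p\delta^{-1}$, the subgroup $\Gamma$ is normal in
$B=\langle\Gamma,d_q\rangle$. We have $\theta(\Gamma)\subset H_1(F)$, and
$\theta(d_q)$ has infinite order modulo $H_1(F)$. Thus
$\Ker\theta\subset\Gamma$, so that $\Ker\theta$ is generated by
$B(F)\cap\Ker\theta$ and the $B(F)$-conjugates of $\delta$. These lie in
$L'^{\flat}$ by Lemma~\ref{lem:theta}~(ii) for $S_0$, and $K(z)\subset L'$
follows from Lemma~\ref{lem:theta}~(i).

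Now write $S=A\bs T\bs S'$ with a handle $T$, and let $a,b\subset T$ be
curves with $a\cdot b=1$. Let $c\subset A\bs T$ be a band sum of $a$ and the
core of $A$. By the Birman sequence, $\M(S)$ is generated by $\M(S_0)$, $t_c$
and boundary twists. Fix $t=t_c^{\pm1}$ and put $J=L'\cap t^{-1}L't$. By the
first part, $J$ contains $K(z)$ for every non-separating curve $z\subset S_0$
disjoint from $c$. In particular it contains $P_S(T)$ and $P_S(S')$, and
hence $L(S_0)$ by Proposition~\ref{prop:split}.

We apply Proposition~\ref{prop:descent} to $S_0$, with $\Lambda_1=H_1(T)$ and
$X=\{a,b\}$. Each generic plane to be considered has a basis containing a
vector $u$ or $a+u$, with $u\in H_1(S')$ unimodular. Such a vector is
represented by a curve in $S_0$ disjoint from $c$, so the plane is good. Thus
$J=L'$, and $L'$ is normal in $\M(S)$. Since $\M(S)$ acts transitively on
handles, $L'=L(S)$.
\end{proof}

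\section{Proof of Theorem \ref{th:odd}}\label{sec:odd}

Let $R=N_{2h+1,1}$ with $h\geq9$ be the union of $S\cong\Sigma_{h,2}$ and a
M\"obius band with core $\mu$. We put $P=P_R(S)$. This group is normalized by
$\M(S)$, and it is finitely generated by Propositions~\ref{prop:two}
and~\ref{prop:fg}. All groups $K(z)$ are now taken in $\M(R)$.

Let $z\subset S$ be non-separating, and let $m$ be a one-sided curve which
meets $z$ once and meets the M\"obius band in a single arc. A neighborhood of
$z\cup m$ is a surface $N_{2,1}$. We call its Klein twist \emph{admissible}
for $z$. A neighborhood $M$ of the union of $z$, $m$ and the M\"obius band is
a surface $N_{3,1}$, made of the M\"obius band and a handle $T\supset z$ in
$S$. By change of coordinates, any two admissible twists for $z$ are, up to
inversion, conjugate by an element of $\M(S)$ which fixes $z$ pointwise.

\begin{prop}\label{prop:K}
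If $Z$ is an admissible twist for $z$, then $K(z)\subset\langle P,Z\rangle$.
\end{prop}
\begin{proof}
Put $J=\langle P,Z\rangle$. First we show that $J$ is normalized by every
element of $\M(S)$ which fixes the homology class of $z$. It is normalized by
$L(S)\subset J$. It is also normalized by the boundary twists, by $t_z$, and
by the elements supported in $S\setminus M$, since these commute with $Z$.
The last ones realize all of $\Sp(H_1(T)^\perp)$.

Let $D\cong N_{2,1}$ be the subsurface defining $Z$, and let
$W\subset S\setminus M$ be a handle. Join $D$ to $W$ by a band in $S$ which
starts next to $z$. Then $D\bs W$ contains a curve $c\subset S$ of class
$z+y$, where $y$ is a primitive vector of $H_1(W)$. The twist about
$\partial(D\bs W)$ lies in $P_R(W)Z^{\pm1}$, so it generates $J$ together
with $P$, and it commutes with $t_c$. Hence $t_c$ normalizes $J$. The
stabilizer of $z$ in $\Sp(\Lambda)$ is generated by $\Sp(H_1(T)^\perp)$ and
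the transvections along $z$ and $z+y$. Our assertion now follows from
Lemma~\ref{lem:trans}. In particular, $J$ contains all admissible twists
for~$z$.

By Lemma~\ref{lem:theta}~(i), it remains to prove
$\Ker\theta\subset J^\flat$. Let $\tau$ be the covering involution of
$\widetilde{R^z}$. The preimage of $\mu$ is a circle $C$, which divides this
surface into two copies $F$ and $\tau F$ of $S^z$. We move $p_0,q_0$ inside
$F$ to adjacent points of $C$. Cutting $\tau F$ along an arc from $C$ to its
other boundary component, away from the base points, we obtain a subsurface
$G\cong\Sigma_{h-1,1}$, and
\begin{equation}\label{eq:sum}
H_1(\widetilde{R^z})=H_1(F)\oplus H_1(G).
\end{equation}
Let $\zeta\in B$ be the loop in which $q$ runs along $C$ away from $p_0$
until it comes close to $\tau p_0$, turns around that point, and comes back.
Up to inversion, we obtain the same element if $p$ runs along $C$ away from
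$q_0$ and turns around $\tau q_0$, because both are meridians of
$\{q=\tau p\}$ reached in the same component of
$\{(p,q)\in C\times C\mid q\neq p,\tau p\}$. Modulo $t_z$, the element
$\zeta$ gives an admissible twist. Hence $\zeta\in J^\flat\cap\Ker\theta$. We
need four facts.

\smallskip
(a) \emph{$B$ is generated by $B(F)$, $B(G)$ and $\zeta$.} Indeed,
$\pi_1(\widetilde{R^z})$ is generated by loops in $F$ and $G$. The
fundamental group of the fiber
$\widetilde{R^z}\setminus\{p_0,\tau p_0\}$ of $(p,q)\mapsto p$ is generated
by such loops and the two meridians $\omega$ and $\zeta$.

(b) \emph{$B(F)$ normalizes $J^\flat$, and
$B(F)\cap\Ker\theta\subset J^\flat$.} This follows from the first part of the
proof and Lemma~\ref{lem:theta}~(ii).

(c) \emph{The group $\Delta=B(G)\cap\Ker\theta$ is contained in $J^\flat$.}
Project $G$ to $R^z$ and restore the handle $T_0\supset z$ at the base
points. This gives an orientable subsurface $T_0\bs S'\cong\Sigma_{h,1}$ of
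$R$. It does not lie in $S$, but each of $T_0$ and $S'$ is isotopic into $S$.
By Proposition~\ref{prop:split}, we have $L(T_0\bs S')\subset P$. Now apply
Lemma~\ref{lem:theta}~(ii) to this subsurface.

(d) \emph{$G_q$ normalizes $\langle F_p,\zeta\rangle$, and $G_p$ normalizes
$\langle F_q,\zeta\rangle$.} Up to homotopy, the map
$(p,q)\mapsto(p,\tau q)$ identifies the pairs with $p\in F$ and $q\in\tau F$
with the configuration space of two points in $F$. The loops in which only
the first point moves form a normal subgroup of its fundamental group, and
the image of this subgroup in $B$ is $\langle F_p,\zeta\rangle$. The second
statement is symmetric.
\smallskip

Put $\Gamma=\langle F_p,F_q,\zeta,\Delta\rangle$. For $y\in\pi_1(G)$, let
$y_p\in G_p$ and $y_q\in G_q$ be the corresponding elements. Then $y_q$
normalizes $\Delta$, and by (d) it conjugates $F_p$ and $\zeta$ into
$\Gamma$. Since $y_q\in\Delta y_p^{-1}$, it also conjugates $F_q$ into
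$\Gamma$, again by (d). As $B(G)=\Delta G_q$, we conclude from (a) and
\eqref{eq:BF} that $\Gamma$ is normal in $B$ and that $B=\Gamma B(G)$.

Thus every element of $B$ can be written as $\xi\alpha\beta$, where
$\alpha\in B(F)$, $\beta\in B(G)$, and $\xi$ is a product of
$B(F)$-conjugates of $\zeta^{\pm1}$ and of elements of $\Delta$. By (b) and
(c), we have $\xi\in J^\flat\cap\Ker\theta$. If $\theta(\xi\alpha\beta)=0$,
then $\theta(\alpha)=\theta(\beta)=0$ by \eqref{eq:sum}. Hence
$\alpha,\beta\in J^\flat$, which completes the proof.
\end{proof}

Let $E'$ be the group generated by the $K(z)$ for all non-separating curves
$z\subset S$. It contains $P$, and it is contained in $E(R)$ by
Proposition~\ref{prop:K}.

\begin{prop}\label{prop:klein}
Let $a_1,b_1,\ldots,a_h,b_h,d$ be a basis of $\Lambda$ in which the
$(a_i,b_i)$ are mutually orthogonal planes. For each of the vectors
\begin{equation}\label{eq:list}
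a_i,\quad b_i,\quad a_i\pm b_i\quad(1\leq i\leq h),\qquad a_h+d,
\end{equation}
choose a curve representing it and an admissible twist for that curve. Then
$E'$ is generated by $P$ and these twists.
\end{prop}
\begin{proof}
Let $J$ be the group which they generate. Call a unimodular vector good if
$K(z)\subset J$ for a curve $z$ representing it. By Lemma~\ref{lem:trans},
this depends only on the vector up to sign. By Proposition~\ref{prop:K}, it
holds as soon as $J$ contains one admissible twist for $z$.

If $y,z$ is a frame of good vectors, then $z+y$ is good. To see this,
represent $y$ and $z$ by curves in disjoint handles and choose an admissible
twist $Z$ for $z$ which is supported outside $y$. By \eqref{eq:eichler},
there is $\rho\in\B(y)\cap\M(S)$ sending the class $z$ to $z+y$. The twist
$\rho Z\rho^{-1}$ is admissible for $\rho(z)$, and it lies in
$K(y)Z\subset J$ by \eqref{eq:comm}.

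Let $\mathcal C$ be the smallest set of vectors which contains
\eqref{eq:list} and is closed under change of sign and under sums of frames
of length two. All its elements are good. The transvections along $a_i$,
$b_i$, $a_i-a_{i+1}$ and $a_h+d$ generate $\Sp(\Lambda)$. Let $c$ be one of
these vectors, so that $c\in\mathcal C$, and let $z$ be in \eqref{eq:list}.
Then $z\cdot c\in\{0,\pm1\}$. If $z\cdot c\neq0$, choose an index $j$ not
occurring in $z$ or $c$, and put $u=a_j$ and $v=-(z\cdot c)b_j$. Then the
vectors
$$
z+u,\qquad c+v,\qquad z+c+u+v,\qquad z+c=(z+c+u+v)-(u+v)
$$
successively belong to $\mathcal C$, and similarly $z-c\in\mathcal C$. Thus
the generating transvections and their inverses preserve $\mathcal C$. Hence
$\mathcal C$ contains all unimodular vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:odd}]
By Proposition~\ref{prop:klein}, it suffices to prove $E'=E(R)$. The group
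$\M(R)$ acts transitively on handles and on subsurfaces $N_{2,1}$, whose
complements are non-orientable because the genus of $R$ is odd. So we only
have to show that $E'$ is normal.

The group $\M(N_{g,1})$ is generated by the twists about the curves through
the crosscaps $\{i,i+1\}$ for $1\leq i<g$, the twist about the curve through
the crosscaps $\{1,2,3,4\}$, and a crosscap slide supported in the subsurface
$N_{2,1}$ around the first two crosscaps \cite{ps,stukow}. The twist curves
lie in a neighborhood $\Sigma_{h,1}$ of the chain formed by the first $g-1$
of them, and the core of the first crosscap crosses this neighborhood in a
single arc. So we may assume that the twist curves lie in $S$ and that the
support of the crosscap slide defines an admissible twist. Hence $\M(R)$ is
generated by $\M(S)$ and $\M(M)$, where $M\cong N_{3,1}$ is made of the
M\"obius band and a handle $T\subset S$ as above.

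Let $w\in\M(M)$ slide $T$ once along $\mu$, so that it maps $T$ to itself
reversing the orientation. The action on $H_1(T)$ identifies $\M(N_3)$ with
$\mathrm{GL}(2,\Z)$ by \cite{bc}, so $\M(T)$ and $w$ generate it. The kernel
of $\M(M)\to\M(N_3)$ is generated by $t_{\partial M}$ and the pushes of
$\partial M$ along $\pi^+(N_3)=\pi_1(\Sigma_2)$, and $\pi_1(\Sigma_2)$ is
generated by loops in the two lifts of $T$. The pushes along loops in one
lift lie in $\M(M\cap S)$, and those along loops in the other are their
conjugates by $w$. Therefore
$$
\M(R)=\langle\M(S),w\rangle .
$$

Clearly $\M(S)$ normalizes $E'$. Put $J=E'\cap w^{-1}E'w$. We shall prove
$J=E'$, and the same argument applies to $w^{-1}$. Since $w$ preserves $T$
and is the identity outside $M$, we have
\begin{equation}\label{eq:known}
K(z)\subset J\qquad\text{if }z\subset T\text{ or }z\subset S\setminus M .
\end{equation}
Write $S=S_0\bs A$ with $A$ an annulus and $S_0=T\bs S'$, where $S'$ is
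isotopic into $S\setminus M$. By Proposition~\ref{prop:split}, we have
$L(S_0)\subset J$.

We claim that $L(S_*)\subset J$ implies $P_R(S_*)\subset J$, for $S_*=S_0$
and for $S_*=S$. Let $\Lambda_1=H_1(T)=(a,b)$, and let $\Lambda_0$ be its
orthogonal complement in $H_1(S_*)$. By \eqref{eq:known} and
Lemma~\ref{lem:trans}, the group $J$ contains $K(z)$ for every non-separating
curve $z\subset S_*$ with class in $\Lambda_0$ or $\Lambda_1$. So a plane is
good if it meets $\Lambda_0$ or $\Lambda_1$ non-trivially. We apply
Proposition~\ref{prop:descent} with the generating sets $\{a,b\}$ and
$\{-a,b\}$. All the planes to be considered meet $\Lambda_0$, except for
those of types $(a,b)$ and $(b,-a)$. These two types give the same planes
$$
U=(a+u,\ b+u'),
$$
and if $U$ is generic, then $u,u'$ is a frame in $U^\perp$.

Represent $U$, $u$, $u'$ by a handle $T'$ and curves $y$, $y'$ in $S_*$, all
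disjoint. By \eqref{eq:eichler}, there is $\rho\in\B(y)$ such that $\rho(T')$
represents the good plane $(a,b+u')$. Since $K(y)\subset J$, it follows from
\eqref{eq:comm} that $P_{R\setminus y}(T')\subset J$. In the same way, using
the good plane $(a+u,b)$, we get $P_{R\setminus y'}(T')\subset J$. Hence $U$
is good by Lemma~\ref{lem:vk}, and the claim is proved.

The claim for $S_0$ and Proposition~\ref{prop:two} give $L(S)\subset J$. The
claim for $S$ then gives $P\subset J$. Finally, choose the basis in
Proposition~\ref{prop:klein} with $(a_1,b_1)=H_1(T)$. Then all the vectors
\eqref{eq:list} are represented by curves as in \eqref{eq:known}, and we
conclude that $J=E'$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{th:pencil}]
We first construct a convenient pencil. Regard the M\"obius band in $R$ as a
projective plane with an open disk removed. Take four lines through one point
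of the band, all of which pass through the removed disk. They meet the disk
in four parallel chords. Now replace the disk by
$$
S=T_1\bs T_2\bs\cdots\bs T_h\bs A,
$$
drawn as a horizontal strip with $h$ handles and one hole in a row. Replace
the $i$-th chord by an arc $\alpha_i$ which runs from the top of the strip to
the bottom over the handle $T_i$, and so does not separate $S$. We obtain
four one-sided curves $\nu_i$ through a common point.

The surface $S\setminus\bigcup\alpha_i$ is connected, and it is adjacent to
all the regions into which the lines cut the M\"obius band. Hence the
complement of $\bigcup\nu_i$ is connected. If it were orientable, then
$w_1(R)$ would be a sum of mod $2$ classes dual to some of the $\nu_i$. This
is impossible, because $w_1(R)$ vanishes on $S$ while no non-empty such sum
does. Thus the $\nu_i$ form a pencil. Any two pencils have homeomorphic
neighborhoods and homeomorphic non-orientable complements, so they are
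related by a homeomorphism of $R$. It therefore suffices to treat this one.

Let $J$ be generated by the $E(R\setminus\nu_i)$. By Lemma~\ref{lem:vk},
\begin{equation}\label{eq:twoarcs}
P_R(T)\subset J\quad\text{for every handle }T\subset S
\text{ disjoint from two of the }\alpha_i .
\end{equation}
Put $S_k=T_{k+1}\bs\cdots\bs T_h$. Then \eqref{eq:twoarcs} applies to $T_1$,
to $T_2$ and to all handles in $S_2$.

Let $S_*$ be one of $S_1$, $S_0$, $S$. We claim that $L(S_*)\subset J$
implies $P_R(S_*)\subset J$. Let $\Lambda_1$ be the sum of those $H_1(T_i)$
with $i\leq4$ which lie in $H_1(S_*)$, and let $X$ be a union of bases of
these summands. As $h\geq12$, Proposition~\ref{prop:descent} applies. A plane
of type $(x,x')$ with $x,x'\in X\cup\{0\}$ has zero intersection with at
least two of the arcs $\alpha_i$. So it lies in the homology of the connected
surface obtained by cutting $S_*$ along these two arcs, and it is represented
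by a handle in that surface. It is good by \eqref{eq:twoarcs}, and the claim
follows.

Using Propositions~\ref{prop:split} and~\ref{prop:two} alternately with the
claim, we find that $J$ contains, in this order,
$$
L(S_1),\quad P_R(S_1),\quad L(S_0),\quad P_R(S_0),\quad L(S),\quad P_R(S).
$$

It remains to treat the twists of Proposition~\ref{prop:klein}, where we take
$(a_i,b_i)=H_1(T_i)$. Each vector in \eqref{eq:list} is represented by a
curve $z$ for which some $\alpha_i$ is disjoint from $z$ and
$S\setminus(\alpha_i\cup z)$ is connected. Take an arc in the M\"obius band
parallel to $\nu_i$, and close it up by an arc in $S\setminus\alpha_i$ which
crosses $z$ once. The resulting admissible twist lies in
$E(R\setminus\nu_i)$. Hence $J$ contains $E'=E(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Handle pushes and Klein twists act trivially on integral homology, so all the
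groups below are subgroups of $\I(N_g)$.

Let $g\geq19$ be odd, and let $R$ be the complement of a disk in $N_g$. The
image of $E(R)$ is normal in $\M(N_g)$ and contains the two elements of
Theorem~\ref{th:hk}. Hence it equals $\I(N_g)$, which is finitely generated
by Theorem~\ref{th:odd}.

Let $g\geq28$ be even. For every one-sided curve $\nu$, the surface
$N_g\setminus\nu$ is homeomorphic to $N_{g-1,1}$, so Theorems~\ref{th:odd}
and~\ref{th:pencil} apply to it. Let $Q_1,Q_2,Q_3\cong N_{9,1}$ be disjoint
subsurfaces around the crosscaps $1,\ldots,9$, the crosscaps $10,\ldots,18$
and the crosscaps $19,\ldots,27$. The construction in the preceding proof,
with $h=4$, gives a pencil in each $Q_j$. Let $\mathcal V$ be the set of
these twelve curves and put
$$
J=\langle E(N_g\setminus\nu)\mid\nu\in\mathcal V\rangle\subset\I(N_g).
$$
This group is finitely generated by Theorem~\ref{th:odd}.

We show that $J$ is normal in $\M(N_g)$. Let $f$ be one of the generators
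recalled in the proof of Theorem~\ref{th:odd}, or its inverse. It is
supported around at most four consecutive crosscaps, so its support meets at
most two of the $Q_j$. Let $\nu\in\mathcal V$ lie in $Q_i$. If the support of
$f$ misses $Q_i$, then $f(\nu)=\nu$. Otherwise it misses some $Q_j$ with
$j\neq i$, and then $f(\nu)$ is disjoint from $Q_j$. The pencil in $Q_j$ is
then a pencil in $N_g\setminus f(\nu)$, and Theorem~\ref{th:pencil} gives
$$
fE(N_g\setminus\nu)f^{-1}=E(N_g\setminus f(\nu))\subset J .
$$

Thus $J$ is normal. Each of the two elements of Theorem~\ref{th:hk} is a
Klein twist or a handle push supported outside a one-sided curve, so it lies
in a conjugate of $E(N_g\setminus\nu)$. We conclude that $J=\I(N_g)$, which
completes the proof.
\end{proof}

\begin{remark}
We have not tried to optimize the bounds on $g$. They come from the $8$
planes in Proposition~\ref{prop:descent} and from the three disjoint pencils.
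Our argument says nothing about smaller genus. It also does not produce an
explicit generating set, because of the way Proposition~\ref{prop:fg} is
proved.
\end{remark}

\begin{problem}
Decide whether $\I(N_g)$ is finitely generated for the remaining values
$g\geq4$. For large $g$, find a generating set whose size is polynomial in
$g$, in analogy with \cite{putman}.
\end{problem}

\end{document}
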